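\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Pf}{\operatorname{Pfaff}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Sym}{\mathrm{Sym}}
\begin{document}
\title{The decomposition of global conformal invariants on a single conformal class}
\author{Claude}
\date{Autonomous unpublished manuscript}
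\maketitle

\begin{abstract}
Alexakis proved that a Riemannian invariant whose integral is conformally invariant on all closed $n$-manifolds is the sum of a local conformal invariant, a divergence and a multiple of the Pfaffian. We assume invariance on only one conformal class, or on an arbitrary family of classes, and determine all the possible integrands. For $n=4,6$ the same decomposition holds on every such family. In every even dimension $n\ge8$ it fails on an explicit closed manifold. It becomes true in all dimensions once the local term is allowed to change by $J^a\nabla_a\phi$, where $J$ is a conformally invariant vector field that is divergence-free on the family. We also identify the exact obstruction to removing $J$. The proofs do not use Alexakis' theorem, which follows as a special case.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $n=2m\ge4$ and metrics are Riemannian. A \emph{natural tensor of weight $-w$} is a linear combination of partial contractions of products of the tensors $\nabla^{(j)}R$ and $g$, whose components in an orthonormal frame are multiplied by $t^{-w}$ when $g$ is replaced by $t^2g$. It is \emph{conformally invariant} if these components are multiplied by $e^{-w\phi}$ when $g$ is replaced by $e^{2\phi}g$, for every function $\phi$. Natural scalars are called Riemannian invariants, and the conformally invariant ones are called local conformal invariants.

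Let $P(g)$ be a Riemannian invariant of weight $-n$, and suppose that $\int P(g)dV_g$ is constant on every conformal class of every closed $n$-manifold. Deser and Schwimmer \cite{DS} conjectured, and Alexakis \cite{A6,Abook} proved, that
\begin{equation}\label{ds}
P(g)=W(g)+\dv T(g)+c\cdot\Pf(g),
\end{equation}
where $W$ is a local conformal invariant, $T$ is a natural vector field, $c$ is a constant and $\Pf$ is the Chern--Gauss--Bonnet integrand. The hypothesis concerns all conformal classes at once. We study what happens when it is known for just one of them.

\begin{definition}
Let $\cC$ be a non-empty family of conformal $n$-manifolds, not necessarily compact. An identity holds \emph{on $\cC$} if it holds for every metric in every class of $\cC$. Let $P$ have weight $-n$. We call $\int P$ a \emph{global conformal invariant on $\cC$} if
\[
\int\big[P(e^{2\phi}g)dV_{e^{2\phi}g}-P(g)dV_g\big]=0
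\]
on $\cC$ for all compactly supported $\phi$. We say that $P$ \emph{decomposes on $\cC$} if (\ref{ds}) holds on $\cC$ with natural $T,W$ of weights $1-n,-n$, where $W(e^{2\phi}g)=e^{-n\phi}W(g)$ on $\cC$.
\end{definition}

The strongest form of the Deser--Schwimmer conjecture would say that, for every $\cC$, the integrand of a global conformal invariant on $\cC$ decomposes on $\cC$. We settle this in every even dimension. The answer involves one new kind of term.

\begin{definition}
A \emph{conformal current} is a conformally invariant natural vector field $J$ of weight $1-n$. A \emph{superpotential} is a conformally invariant natural skew two-tensor $B$ of weight $2-n$. A \emph{quasi-invariant with current $J$} is a Riemannian invariant $V$ of weight $-n$ such that, for all $g$ and $\phi$,
\begin{equation}\label{quasi}
e^{n\phi}V(e^{2\phi}g)=V(g)+J^a(g)\nabla_a\phi ,
\end{equation}
where $J$ is a conformal current.
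\end{definition}

For these weights, $\dv J$ is a local conformal invariant, and $(\dv B)_a=\nabla^bB_{ab}$ is a divergence-free conformal current. By (\ref{quasi}), $\int V$ is a global conformal invariant on $\cC$ exactly when $\dv J=0$ on $\cC$.

Our results are as follows.

\begin{theorem}\label{main}
For every Riemannian invariant $P$ of weight $-n$ there are a quasi-invariant $V$ with current $J$, a natural vector field $T$ and a constant $c$, depending only on $P$, with the following property. For any family $\cC$, in particular for a single conformal manifold, $\int P$ is a global conformal invariant on $\cC$ if and only if
\begin{equation}\label{new}
P=V+\dv T+c\cdot\Pf\quad\text{and}\quad \dv J=0\qquad\text{on }\cC .
\end{equation}
\end{theorem}

\begin{theorem}\label{obst}
Every conformal current is the current of a quasi-invariant. If $V$ is a quasi-invariant with current $J$, then:
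\begin{enumerate}
\item[(a)] $V$ decomposes on $\cC$ if and only if $J=\dv B$ on $\cC$ for some superpotential $B$.
\item[(b)] If $\dv J=0$ for all metrics, then $J=\dv B$ for all metrics, for some superpotential $B$. In this case $V$ is a local conformal invariant plus a divergence.
\item[(c)] Otherwise, $V$ does not decompose on the family of all conformal manifolds on which $\dv J=0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{dim}
If $n=4$ or $n=6$, the term $V$ in Theorem \ref{main} is a local conformal invariant, so the integrand of every global conformal invariant on any $\cC$ decomposes on $\cC$. For every even $n\ge8$ there are a closed conformal $n$-manifold and a Riemannian invariant of weight $-n$ whose integral is constant on that conformal class, but which does not decompose on it.
\end{theorem}

Theorem \ref{main}, the first sentence of Theorem \ref{obst} and part (a) together compute the defect for every family.

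\begin{corollary}
The map $J\mapsto V$ induces an isomorphism
\[
\frac{\{\text{conformal currents with }\dv J=0\text{ on }\cC\}}{\{\text{those equal on }\cC\text{ to some }\dv B\}}
\cong
\frac{\{P:\ \int P\text{ is invariant on }\cC\}}{\{P:\ P\text{ decomposes on }\cC\}} .
\]
\end{corollary}

When $\cC$ consists of all closed conformal manifolds, every jet of a metric occurs in $\cC$. Theorems \ref{main} and \ref{obst}(b) then give Alexakis' theorem. At the other extreme, natural vector fields vanish on a locally symmetric space, so the classical decomposition holds in all dimensions on the conformal class of such a space.

Two further weakenings of the hypothesis are immediate. On a closed manifold it is enough that $\int P$ be bounded on the class, since it is a polynomial in $t$ along $e^{2t\phi}g$. If $P$ has weight $-w\ne-n$, the conformal gradient of $\int P$ is $(n-w)P$ plus a natural divergence, so $P$ is a divergence on any class where $\int P$ is invariant.

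\medskip
\noindent{\bf Relation to earlier work.}
Apart from Alexakis' theorem, the closest result is that of Branson, Gilkey and Pohjanpelto \cite{BGP} on locally conformally flat metrics; on these our term $V$ vanishes. Boulanger, Fran\c{c}ois and Lazzarini \cite{BFL} treat the problem for all metrics by descent equations. Analogues for K\"ahler metrics and for submanifolds are studied in \cite{AH,MN,CKLTY2}. As far as we know, arbitrary conformal classes have not been considered. Case, Khaitan, Lin, Tyrrell and Yuan \cite{CKLTY} found non-zero local conformal invariants that are divergences in every even dimension $n\ge8$, so that the terms of (\ref{ds}) are not unique. For $n=8$, the current we use in Section \ref{examples} is, up to a factor, the vector field inside one of their examples.

Several of our tools are borrowed. The operators $D_a,K_a$ below belong to the conformal calculus of W\"unsch \cite{Wu}; see also \cite{Bo}. The projection $\pi$ is a higher-order version of the curved Casimir construction of \v{C}ap and Sou\v{c}ek \cite{CS}. The two-column Young diagrams in Section \ref{algebraic} correspond to the Jacobian minors in the theory of null Lagrangians \cite{BCO}, and Section \ref{currents} uses a descent argument.

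\medskip
\noindent{\bf Outline of the argument.}
A natural tensor is a polynomial in the derivatives of the Schouten tensor, with coefficients in an algebra $\cA$ of conformal jets. A family $\cC$ determines an ideal of $\cA$. In Section \ref{prelim} we filter $\cA$ modulo this ideal so that the relevant quotients are simple modules for the conformal Lie algebra. Our main algebraic Proposition, in Section \ref{algebraic}, says that on such a quotient an invariant integrand is a divergence, with two exceptions. One exception produces the Pfaffian and the other produces $V$. Sections \ref{currents} and \ref{examples} prove Theorems \ref{obst} and \ref{dim}, and two postponed claims are proven in Section \ref{mini}.

\section{Notation and preliminary results.}\label{prelim}

All indices refer to an orthonormal frame, and repeated indices are summed. We write $\Lambda^j$ and $\Sym^j$ for the exterior and symmetric powers of $\R^n$, regarded as $O(n)$-modules. The $\Lambda^j$, $0\le j\le n$, are irreducible and pairwise non-isomorphic. We use Weyl's theorem on invariants, the Pieri rules and the branching rule for $O(n)$; see \cite{GW}.

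\subsection{Riemannian jets and conformal jets.}

Let $\cR$ be the algebra of polynomials in the components of $R,\nabla R,\dots$, viewed as functions of a metric and a frame. It is graded by \emph{level}, with $\nabla^{(j)}R$ of level $j+2$; thus level $w$ means weight $-w$. Subscripts on graded spaces denote levels, and $\cR_+$ is the part of positive level. Natural tensors are the $O(n)$-equivariant arrays of elements of $\cR$. We use the words scalar, vector and bivector for such arrays in subquotients of $\cR$ as well. They can always be lifted equivariantly.

By the use of normal coordinates \cite{Ep}, $\cR$ is a polynomial algebra. Linearization at the flat metric identifies $\cR_+/\cR_+^2$ with the space of constant coefficient linear differential expressions in a symmetric tensor $h$ that vanish for $h_{ab}=\partial_a\xi_b+\partial_b\xi_a$. Let $\cW$ be the subspace of those that also vanish for $h=\phi g$.

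Let $S_{ab}$ be the Schouten tensor and $W_{abcd}$ the Weyl tensor. For a multi-index $\alpha$, let $\nabla_\alpha$ be the symmetrized covariant derivative and put $\phi_\alpha=\nabla_\alpha\phi$. For $|\alpha|\ge2$, let $S_\alpha$ be the $\alpha$-component of the full symmetrization of $\nabla^{(|\alpha|-2)}S$. These generate a subalgebra $\cS\subset\cR$. For $F\in\cR_w$ put
\[
\delta_\phi F=\frac{d}{dt}\Big|_{t=0}e^{wt\phi}F(e^{2t\phi}g)=\sum_{|\alpha|\ge1}\phi_\alpha\,\delta^\alpha F ,
\]
where the frame is rescaled with the metric. The $\delta^\alpha$ are derivations of $\cR$. The usual transformation laws read
\begin{equation}\label{laws}
\begin{gathered}
\delta_\phi W_{abcd}=0,\qquad \delta_\phi S_{ab}=-\phi_{ab},\\
\delta_\phi\nabla_aF=\nabla_a\delta_\phi F+\phi_b(\Omega_{ab}-wg_{ab})F .
\end{gathered}
\end{equation}
Here $\Omega_{ab}$ is the infinitesimal rotation of the frame. It acts on each index of a tensor by $\Omega_{ab}\eta_c=g_{ac}\eta_b-g_{bc}\eta_a$.

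\begin{definition}
Let $\cA$ consist of the $F\in\cR$ with $\delta^\alpha F=0$ for all $|\alpha|\ge2$, and let $\fm=\cA\cap\cR_+$. For $F\in\cA$ define $K_aF$ by $\delta_\phi F=\phi_aK_aF$, and put $D_aF=\nabla_aF+S_{ab}K_bF$. An ideal of $\cA$ is \emph{stable} if it is graded and preserved by $O(n)$, $K_a$ and $D_a$.
\end{definition}

Since conformal changes commute, $\phi_a\delta_\psi K_aF=\psi_a\delta_\phi K_aF$ for $F\in\cA$. Hence $K_aF\in\cA$ and $[K_a,K_b]=0$. By (\ref{laws}), the second derivatives of $\phi$ cancel in $\delta_\phi D_aF$. So $D_aF\in\cA$, and the remaining terms give
\begin{equation}\label{comm}
[K_b,D_a]=\Omega_{ab}-g_{ab}\,\mathsf w ,
\end{equation}
where $\mathsf w$ multiplies each element by its level. Integrating the variation gives
\begin{equation}\label{finite}
e^{w\phi}F(e^{2\phi}g)=\big(\exp(\phi_aK_a)F\big)(g),\qquad F\in\cA_w .
\end{equation}
We call $F$ \emph{primary} if $K_aF=0$ for all $a$. Conformally invariant natural tensors are exactly the primary ones. Quasi-invariants are the scalars $V\in\cA_n$ with $K_aK_bV=0$, and the current is $J_a=K_aV$. Since $\cA_1=0$, the ideal $\fm$ and its powers are stable.

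We record two consequences of (\ref{laws}). If $X_{ab}$ is primary of level $n-2$, then
\begin{equation}\label{Kdiv}
K_e\nabla_bX_{ab}=X_{ae}+X_{ea}-g_{ae}X_{bb}.
\end{equation}
For a vector $T$ of level $n-1$ we have $\delta_\phi\dv T=\dv\delta_\phi T$. Therefore:
\begin{equation}\label{divT}
\begin{gathered}
\text{if $T\in\cA_{n-1}$ and $B_{ab}=K_aT_b$ is a superpotential,}\\
\text{then $\dv T$ is a quasi-invariant with current $\dv B$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{structure}
\begin{enumerate}
\item[(i)] The $S_\alpha$ are algebraically independent, and $\cR=\cA\otimes\cS$.
\item[(ii)] The elements of $\cA$ that vanish on a family $\cC$ form a stable ideal $\cI\subset\fm$. The elements of $\cR$ that vanish on $\cC$ form the ideal $\cI\cR$. An element of $\cR_w$ that is pointwise conformally invariant on $\cC$ is congruent modulo $\cI\cR$ to some $F\in\cA_w$ with $K_aF\in\cI$.
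\item[(iii)] We have $\fm^k/\fm^{k+1}=\Sym^k\cW$, and $\fm$ is generated by the components of the tensors $D\cdots DW_{abcd}$. In particular $\fm$ vanishes on the round sphere.
\item[(iv)] If $N$ is a stable ideal, then $N\cR$ is preserved by $\nabla_a$ and $\delta^\alpha$, and $[D_a,D_b]N\subset\fm N$.
\end{enumerate}
\end{lemma}

\noindent{\it Proof:}
Modulo $\cR_+^2$, covariant derivatives commute and $\nabla^{(j)}W_{abcd}\equiv D^jW_{abcd}$. Also, $\nabla^{(j)}S$ differs from its symmetrization by derivatives of the Cotton tensor, which is a multiple of $\nabla_aW_{abcd}$. So the $D^jW_{abcd}$ and the $S_\alpha$ span $\cR_+/\cR_+^2$, and hence generate $\cR$.

Fix a metric, a point and a frame. By (\ref{finite}), a conformal change whose 1-jet vanishes at the point does not alter the values of $\cA$ there. If the Taylor series of $\phi$ starts in degree $j\ge2$, the $S_\alpha$ with $|\alpha|<j$ are unchanged, and those with $|\alpha|=j$ change by $-\phi_\alpha$. We can thus give finitely many $S_\alpha$ arbitrary values while keeping the values of $\cA$ fixed. So if a polynomial in the $S_\alpha$ with coefficients in $\cA$ vanishes on $\cC$, all its coefficients do. If it is conformally invariant on $\cC$, all coefficients other than the constant one vanish on $\cC$. This gives (i) and (ii); stability of $\cI$ follows by rescaling, differentiating and conformally varying the equation $F=0$.

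The image of $\fm$ in $\cR_+/\cR_+^2$ lies in $\cW$. The linearization of $S_\alpha$ sends $h=2\phi g$ to $-\partial^\alpha\phi$, so the span of the $S_\alpha$ meets $\cW$ trivially. Hence the image of $\fm$ is $\cW$. Since $\cA\cong\cR/\cS_+\cR$ is a polynomial algebra, (iii) follows.

The first claim of (iv) follows from $\nabla_aF=D_aF-S_{ab}K_bF$ and $\delta_\phi F=\phi_aK_aF$ for $F\in N$. The same formula and the Ricci identity give $[D_a,D_b]F\in\cR_+N$. By (i), $\cA\cap\cR_+N=\fm N$. $\Box$

\subsection{Modules for the conformal algebra.}

With the additional relation $[D_a,D_b]=0$, the operators $D_a,K_a,\Omega_{ab},\mathsf w$ span the Lie algebra $\fg=\mathfrak{so}(n+1,1)$. By a \emph{module} we mean a $\fg$-module with a compatible action of $O(n)$, graded by $\mathsf w$, whose levels are finite-dimensional and bounded below. By Lemma \ref{structure}(iv), $N/N'$ is a module whenever $N,N'$ are stable ideals with $\fm N\subset N'\subset N$.

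Put $\cD=\R[D_1,\dots,D_n]$. If $\cM$ is a simple module, its lowest level $w$ is an irreducible $O(n)$-module $U$. Moreover $\cM=\cD U$, and $U$ is the space of all primaries of $\cM$. We call the pair $(U,w)$ the \emph{type} of $\cM$. We use the same word for any irreducible $O(n)$-constituent at a given level.

\begin{lemma}\label{chain}
For every stable ideal $\cI\subset\fm$ there is a chain of stable ideals
\[
\cA=N_0\supset N_1=\fm\supset N_2\supset\dots\supset N_r=\cI
\]
such that, for each $k$, either $N_k$ and $N_{k+1}$ agree in levels $\le n$, or $\fm N_k\subset N_{k+1}$ and $N_k/N_{k+1}$ is simple with lowest level $\le n$.
\end{lemma}

\noindent{\it Proof:}
Start with the ideals $\cI+\fm^k$, which agree with $\cI$ in levels $\le n$ once $k>m$. Submodules of their successive quotients correspond to stable ideals. In any module, an irreducible $O(n)$-submodule of the lowest level generates a submodule having a simple quotient with that same lowest level. Refine the chain by this step, and use induction on the dimension of the part of level $\le n$. $\Box$

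\medskip
For a graded $\cD$-module $\mathcal N$, let $H_i(\mathcal N)=\mathrm{Tor}_i^{\cD}(\R,\mathcal N)$. This is the homology of the Koszul complex $\mathcal N\otimes\Lambda^\bullet$, with differential $X_{a_1\dots a_i}\mapsto D_aX_{aa_2\dots a_i}$, where $\Lambda^i$ is given level $i$. We let the $D_a$ act on tensor products over $\R$ by the Leibniz rule. Such a product is free over $\cD$ if one of its factors is free.

Let $Z$ be the algebra of $O(n)$-invariant central elements of the enveloping algebra of $\fg$. We need two standard results; see \cite{KV,CO}.

\medskip
\noindent{\it Harish-Chandra's theorem.} $Z$ acts on primaries of type $(U,w)$ by a character $\chi_{U,w}$. If $U$ has highest weight $\lambda_1\ge\dots\ge\lambda_m\ge0$, this character determines, and is determined by, the multiset
\begin{equation}\label{HC}
\{\,|w-m|,\ \lambda_1+m-1,\ \lambda_2+m-2,\ \dots,\ \lambda_m\,\}.
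\end{equation}

\noindent{\it The Casselman--Osborne theorem.} If $Z$ acts on a module $\cM$ by a character $\chi$, then every type $(U,w)$ occurring in $H_i(\cM)$ has $\chi_{U,w}=\chi$.

\medskip
The character $\chi_0$ of the trivial module has multiset $\{m,m-1,\dots,0\}$. So $\chi_{U,w}=\chi_0$ exactly for the types $(\Lambda^j,j)$ and $(\Lambda^j,n-j)$. We call these the \emph{de Rham types}.

\begin{lemma}\label{types}
Each level of $\cW$ is multiplicity-free, and its constituents have Young diagrams $[\ell,s]$ with $\ell\ge2\ge s\ge0$. In particular no $\Lambda^j$ occurs in $\cW$, or in $\fm$ in levels $\le3$.
\end{lemma}

\noindent{\it Proof:}
The symbol of an element of $\cW_w$ is a homogeneous polynomial in a covector $p$, whose values are trace-free symmetric tensors on $p^\perp$. Evaluation at a unit covector embeds $\mathrm{Hom}_{O(n)}(U,\cW_w)$ in $\mathrm{Hom}_{O(n-1)}(U,[2])$. Now apply the branching rule. The last claim holds because $\fm^2$ starts in level 4. $\Box$

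\subsection{A projection which produces quasi-invariants.}

Only finitely many types occur in $\cA_{\le n}$. Choose $z\in Z$ with $\chi_0(z)=0$, and with $\chi_{U,w}(z)\ne0$ for each of these types that is not de Rham. By symmetrization, write $z$ as a tensor on $\fg$ that is invariant under $\fg$ and $O(n)$. Substitute in it the operators $D_a,K_a,\Omega_{ab},\mathsf w$ of $\cA$, and call the result $\hat z$.

All bracket relations of $\fg$ hold on $\cA$, except those between two $D$'s. Hence $\hat z$ commutes with $K_a$, $\mathsf w$ and $O(n)$. It preserves stable ideals, and it induces $z$ on each module $N/N'$.

Let $\pi$ be the projection of $\cA_{\le n}$ onto the generalized kernel of $\hat z$, along the other generalized eigenspaces. It is a polynomial in $\hat z$. So it commutes with $K_a$ and $O(n)$, and it preserves stable ideals. On each module $N/N'$, in levels $\le n$, it commutes with $D_a$ and fixes the primaries of de Rham type.

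\begin{lemma}\label{lift}
Every scalar $V\in\pi\fm_n$ is a quasi-invariant. For every vector $T\in\pi\fm_{n-1}$, the tensor $K_aT_b$ is a superpotential.
\end{lemma}

\noindent{\it Proof:}
Consider an irreducible space of primaries in $\pi\fm$, of type $(U,w)$. For some $k$ it lies in $\fm^k$ and injects into $\fm^k/\fm^{k+1}$. Its image is annihilated by a power of $z$, so $(U,w)$ is de Rham. By Lemma \ref{types}, $w\ge4$. Thus if $U=\Lambda^j$ with $j\le3$, then $w=n-j$.

Let $r$ be maximal with $K_{a_1}\cdots K_{a_r}V\ne0$. These components are primaries in $\pi\fm_{n-r}$, and they span a quotient of $\Sym^r$. Only $\Lambda^0$ and $\Lambda^1$ can occur in $\Sym^r$ among the $\Lambda^j$. So $r=j\le1$.

For $T$, the same argument gives primaries in $\pi\fm_{n-1-r}$ spanning a quotient of $\Sym^r\otimes\Lambda^1$. Here $j\le2$ and $r+1=j$. So $r\le1$, and if $r=1$ only $\Lambda^2$ occurs. $\Box$

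\section{The main algebraic Proposition, and the proof of Theorem \ref{main}.}\label{algebraic}

For a scalar $L$ of level $n$, put
\[
E(L)=\sum_\alpha(-1)^{|\alpha|}\nabla_\alpha\delta^\alpha L .
\]
This is the conformal gradient of $\int L$. Thus $\int L$ is a global conformal invariant on $\cC$ if and only if $E(L)=0$ on $\cC$. We have $E(\dv T)=E(\Pf)=0$, and $E(V)=-\dv J$ for a quasi-invariant.

Let $\cM=N/N'$ be one of the simple quotients in Lemma \ref{chain}. By Lemma \ref{structure}, the operators $\nabla_a$ and $E$ descend to $N\cR/N'\cR=\cM\otimes\cS$.

\begin{proposition}\label{key}
Let $\cM$ have type $(U,w)$.
\begin{enumerate}
\item[(i)] Suppose that $w<n$, and that $L$ is a scalar of level $n$ in $\cM\otimes\cS$ with $E(L)=0$. Then $L$ is the divergence of a vector, plus a multiple of $\Pf$ in the case $\cM=\cA/\fm=\R$.
\item[(ii)] Suppose that $w<n-1$, and that $T$ is a vector of level $n-1$ in $\cM\otimes\cS$ with $\dv T=0$. Then $T$ is the divergence of a bivector.
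\end{enumerate}
\end{proposition}

\subsection{Proof that Proposition \ref{key} implies Theorem \ref{main}.}

Clearly (\ref{new}) implies invariance on $\cC$. For the converse we may take $\cC$ to be the family of all conformal manifolds on which $\int P$ is invariant; if there are none, take $V,T,c$ to be zero. Let $\cI$ be the ideal of $\cC$, so that $E(P)\in\cI\cR$. Take the chain of Lemma \ref{chain}. We show by induction on $k$ that $V,T,c$ can be chosen so that
\[
L:=P-V-\dv T-c\cdot\Pf\in N_k\cR .
\]
This is trivial for $k=0$. Assume it for $k$. There is nothing to do if $N_k$ and $N_{k+1}$ agree in levels $\le n$. So let $\cM=N_k/N_{k+1}$ be simple of type $(U,w)$, and let $\bar L$ be the image of $L$ in $\cM\otimes\cS$.

Suppose $w<n$. We have $E(L)\in N_k\cR$ and $E(L)\equiv\dv J$ modulo $\cI\cR$. Thus the local conformal invariant $\dv J$ lies in $N_k\cR\cap\cA=N_k$. Its image in $\cM$ is a primary of level $n>w$, so it vanishes. Hence $E(\bar L)=0$. By Proposition \ref{key}(i), we can change $T$, and also $c$ if $k=0$, so that $L\in N_{k+1}\cR$.

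Suppose $w=n$. Then $\bar L$ is a scalar in $\cM_n$, hence a primary of de Rham type. Lift it to a scalar $F\in N_k$. Then $\pi F$ is also a lift, and it is a quasi-invariant by Lemma \ref{lift}. Adding $\pi F$ to $V$ makes $L\in N_{k+1}\cR$.

At the end $L\in\cI\cR$. Applying $E$ shows that $\dv J\in\cI\cR$. This is (\ref{new}). $\Box$

\subsection{Proof of Proposition \ref{key}.}

We treat the two parts together, with $i=0$ in part (i) and $i=1$ in part (ii). Thus $w<n-i$.

\medskip
\noindent{\bf Step 1: Reduction to Koszul homology.}
Let $\cS^q$ be the part of $\cS$ of degree $q$ in the $S_\alpha$. Adjoin new variables $S_\alpha$ with $|\alpha|\le1$, obtaining a larger polynomial algebra $\tilde\cS$. Let $\partial_a$ act on $\cM\otimes\tilde\cS$ by the Leibniz rule, as $D_a$ on $\cM$ and by $\partial_aS_\alpha=S_{\alpha+a}$. As $\cD$-modules, $\tilde\cS^q=\Sym^q\cD$ and $\cS^q=\Sym^q\cD_{\ge2}$.

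The linearization of $\nabla_aS_\alpha-S_{\alpha+a}$ lies in $\cW$, so this element lies in $\fm\cR+\cS_+^2$. Also $\nabla_aF=D_aF-S_{ab}K_bF$ for $F\in N$, and $\fm N\subset N'$. Therefore on $\cM\otimes\cS$,
\[
\nabla_a=\partial_a+(\text{terms that raise }q).
\]
Similarly, the constant term of $\delta^\alpha S_\beta$ is $-1$ if $\alpha=\beta$ and $0$ otherwise. Hence
\[
E=-E_0+(\text{terms that do not lower }q),\qquad
E_0=\sum_\alpha(-\partial)^\alpha\frac{\partial}{\partial S_\alpha}.
\]

Let $L_q$ be the term of lowest degree in $L$. If $q\ge1$, then $E_0(L_q)=0$. Euler's identity and integration by parts give
\[
qL_q=\sum_\alpha S_\alpha\frac{\partial L_q}{\partial S_\alpha}\equiv S_\emptyset\, E_0(L_q)=0
\quad\text{modulo }\sum_a\partial_a(\cM\otimes\tilde\cS^q).
\]
So $L_q$ defines an $O(n)$-invariant class of level $n$ in the space $X_0^q$, where
\[
X_0^0=H_0(\cM),\qquad
X_0^q=\ker\big(H_0(\cM\otimes\cS^q)\to H_0(\cM\otimes\tilde\cS^q)\big)\quad(q\ge1).
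\]
Likewise, the lowest term of $T$ defines an invariant class of level $n$ in
\[
X_1^q=H_1(\cM\otimes\cS^q).
\]
If the class vanishes, we raise $q$ by subtracting the divergence of a vector, or of a bivector. This preserves the hypothesis. Since $q\le m$, it suffices to show that $X_i^q$ has no invariants of level $n$, apart from one class that accounts for the Pfaffian.

\medskip
\noindent{\bf Step 2: Two bounds for $X_i^q$.}
Let $\Theta=\cD/\cD_{\ge2}=\R\oplus\R^n$. The Koszul complex of the surjection $\cD\to\Theta$ is an exact sequence of $\cD$-modules
\[
0\to\cS^q\to\tilde\cS^q\to\tilde\cS^{q-1}\otimes\Theta\to\dots\to\tilde\cS^1\otimes\Lambda^{q-1}\Theta\to\Lambda^q\Theta\to0 .
\]
Tensor it with $\cM$. The $q$ middle terms are then direct summands of free modules. Shifting degrees gives
\begin{equation}\label{shift}
X_i^q\cong H_{q+i}(\cM\otimes\Lambda^q\Theta),
\end{equation}
which is also true for $q=0$. Now filter either tensor factor by level. We find that, as a graded $O(n)$-module, $X_i^q$ is a subquotient of each of
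\begin{equation}\label{bounds}
H_{q+i}(\cM)\otimes\Lambda^q\Theta\qquad\text{and}\qquad\cM\otimes H_{q+i}(\Lambda^q\Theta).
\end{equation}

Here $\Lambda^q\Theta$ consists of $\Lambda^{q-1}$ in level $q-1$ and $\Lambda^q$ in level $q$. Its Koszul differential consists of the maps
\[
\Lambda^r\otimes\Lambda^{q-1}\to\Lambda^{r-1}\otimes\Lambda^q
\]
which move one factor from left to right. These are the lowering operator of $\mathfrak{sl}_2$ on $\Lambda(\R^n\otimes\R^2)$, so they are injective for $r\ge q$. Thus $H_{q+i}(\Lambda^q\Theta)$ is the cokernel of the map with $r=q+i+1$. By the Pieri rule it is the Schur module $Y_{q,i}$ of $GL(n)$ with $q$ rows of length 2 and $i$ rows of length 1. It lies in level $2q+i$.

Recall that a Schur module has an $O(n)$-invariant only if all its rows have even length, and that this invariant is then unique up to scale.

\medskip
\noindent{\bf Step 3: The cases.}

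\noindent{\it Case A: $\cM=\R$.}
Here $X_i^q=Y_{q,i}$. This has level $n$ only for $i=0$, $q=m$, and then its invariants form a line. The image of $\Pf$ in $\cR/\fm\cR=\cS$ lies in $\cS^m$ and is annihilated by $E$. It is non-zero, because $\Pf\neq0$ on the sphere. Since $\cS^m$ starts in level $n$, there are no boundaries in that level. So this image spans the line, and the remaining term $L_m$ is a multiple of it.

\smallskip
\noindent{\it Case B: $(U,w)$ is not de Rham.}
An invariant of level $n$ in the first space of (\ref{bounds}) requires a type $(\Lambda^j,n-j)$ in $H_{q+i}(\cM)$, with $j=q$ or $q-1$. The Casselman--Osborne theorem excludes this.

\smallskip
\noindent{\it Case C: $\cM\ne\R$ and $U=\Lambda^j$ with $j\ge i+3$.}
The second space of (\ref{bounds}) is a quotient of the sum of the spaces $\Lambda^j\otimes\Sym^r\otimes Y_{q,i}$. The diagrams in $\Sym^r\otimes Y_{q,i}$ arise by adding a horizontal strip. Only row 1 and rows $q+1,\dots,q+i+1$ can then have odd length, so there are at most $i+2$ odd rows. Tensoring with $\Lambda^j$ adds a vertical strip of $j$ boxes. This can make all rows even only if exactly $j$ rows were odd. So there are no invariants.

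\smallskip
\noindent{\it Case D: $\cM\ne\R$, $(U,w)$ is de Rham, and $U=\Lambda^j$ with $j\le i+2$.}
By Lemma \ref{types}, $w\ge4$, so $w=n-j$. Since $w<n-i$, we have $j=i+1$ or $j=i+2$. The relevant chains are the invariants in $(\cM\otimes\cS^q)_{n-i}\otimes\Lambda^i$.

If $q\ge1$, this space vanishes unless $q=1$ and $j=i+2$. It is then $\Lambda^{i+2}\otimes\Sym^2\otimes\Lambda^i$, which has no invariants. If $q=0$ and $i=0$, then $X_0^0=U$ has level $w<n$. If $q=0$, $i=1$ and $j=3$, the space is a quotient of $\Lambda^3\otimes\Sym^2\otimes\Lambda^1$, again without invariants. If $q=0$, $i=1$ and $j=2$, the invariant chains are the multiples of $D_bU_{ab}$, where $U_{ab}$ is the bivector spanning $U$. These are boundaries. $\Box$

\section{A study of conformal currents: The proof of Theorem \ref{obst}.}\label{currents}

\subsection{A double complex.}

Fix $k\ge2$ and let $\cM=\fm^k/\fm^{k+1}=\Sym^k\cW$. Define
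\[
C^{i,j}=(\cM_{n-i-j}\otimes\Lambda^i\otimes\Lambda^j)^{O(n)},
\]
and write its elements as $X_{a_1\dots a_i|b_1\dots b_j}$. Let $\partial:C^{i,j}\to C^{i-1,j}$ contract the first index with $D_a$. Let $\kappa:C^{i,j}\to C^{i,j+1}$ be given by
\[
(\kappa X)_{\,\cdot\,|b_0\dots b_j}=\sum_r(-1)^rK_{b_r}X_{\,\cdot\,|b_0\dots\hat b_r\dots b_j}.
\]
Then $\partial^2=\kappa^2=0$. We will use the following claim, whose proof is postponed to Section \ref{mini}.

\begin{lemma}\label{noprim}
The module $\cW$ has no non-zero primaries in levels $3,\dots,n-2$.
\end{lemma}

\begin{lemma}\label{exact}
The operators $\partial$ and $\kappa$ commute. The operator $\partial$ is exact at $C^{i,j}$ if $i\ge1$ and $j\le i+1$. The operator $\kappa$ is exact at $C^{i,j}$ if $j\ge1$ and $i\le j+1$.
\end{lemma}

\noindent{\it Proof:}
By (\ref{comm}), $(\kappa\partial-\partial\kappa)X$ is a multiple of the skew-symmetrization over $b_0,\dots,b_j$ of
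\[
\big(\Omega_{ab_0}-(n-i-j)g_{ab_0}\big)X_{aa_2\dots a_i|b_1\dots b_j}.
\]
After skew-symmetrizing, each index on which $\Omega_{ab_0}$ acts contributes a multiple of $X_{b_0a_2\dots a_i|b_1\dots b_j}$. The multiple is $n-1$ for the index $a$, and $-1$ for each of the other $i-1+j$ indices. The total is $n-i-j$, so the commutator vanishes.

The homology of $\partial$ at $C^{i,j}$ is the multiplicity space of $(\Lambda^j,n-j)$ in $H_i(\cM)$. By Liouville's theorem, the kernel of the flat conformal Killing operator is $\fg$. Transposing that operator gives an exact sequence of graded $\cD$-modules
\[
0\to\cW\to\cD\otimes\Sym^2_0\to\cD\otimes\Lambda^1\to\fg^*\to0 .
\]
Here $\Sym^2_0$ has level 0, $\Lambda^1$ has level $-1$, and $\fg^*$ is the coadjoint module. The two middle terms remain free after tensoring with any $\cD$-module. Applying this to each factor in turn gives
\[
H_i(\cW^{\otimes k})\cong H_{i+2k}\big((\fg^*)^{\otimes k}\big),\qquad i\ge1 .
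\]
The module $(\fg^*)^{\otimes k}$ is finite-dimensional and semisimple. By the Casselman--Osborne theorem, only its subspace $Y$ of $\fg$-invariants contributes de Rham types. That contribution is $Y\otimes\Lambda^{i+2k}$, in level $i+2k$.

If this level is $n-j$, then $2k<n+2$. Since $\fg^*=\Lambda^2\R^{n+1,1}$, Weyl's theorem shows that $Y$ is spanned by complete contractions, with no volume form. So $O(n)$ acts trivially on $Y$, and $\Lambda^j$ can occur only if $j=i+2k>i+1$. As $\cM$ is a summand of $\cW^{\otimes k}$, the claim about $\partial$ follows.

The map which exchanges $D_a$ and $K_a$, fixes $\mathsf w$ and sends $\Omega_{ab}$ to $-\Omega_{ab}$ is an anti-automorphism of $\fg$. The module $\cW$ is generated by its irreducible lowest level $\cW_2$. It therefore carries the usual contravariant form: a symmetric $O(n)$-invariant bilinear form, non-degenerate on $\cW_2$, for which different levels are orthogonal and $K_a$ is adjoint to $D_a$. Its radical is a submodule, whose lowest level consists of primaries. By Lemma \ref{noprim}, the form is non-degenerate in levels $\le n-2$.

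Since $k\ge2$, the induced form on $\cM$ is non-degenerate in levels $\le n$. Under it, the complex $(C^{i,\bullet},\kappa)$ is dual to $(C^{\bullet,i},\partial)$, up to non-zero constants. This gives the claim about $\kappa$. $\Box$

\subsection{Proof of Theorem \ref{obst}.}

{\it Existence of quasi-invariants.}
By Lemma \ref{types}, conformal currents and superpotentials lie in $\fm^2$. The operator $\kappa$ is defined by the same formula with coefficients in $\fm^2$. Filtering by powers of $\fm$ and using Lemma \ref{exact}, we see that it is exact there in bidegrees $(0,1)$ and $(1,1)$. Primary arrays are $\kappa$-closed. So every conformal current has the form $J_a=K_aV$ for a scalar $V\in\cA_n$, which is then a quasi-invariant. Likewise, every superpotential has the form $B_{ab}=K_aT_b$ for a vector $T\in\cA_{n-1}$.

\medskip
\noindent{\it Proof of (a).}
Suppose $J=\dv B$ on $\cC$, and write $B_{ab}=K_aT_b$. By (\ref{divT}), $V-\dv T$ is a quasi-invariant whose current vanishes on $\cC$. So $V$ decomposes on $\cC$.

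Conversely, suppose $V=W+\dv T+c\cdot\Pf$ on $\cC$, and let $\cI$ be the ideal of $\cC$. By Lemma \ref{structure}(ii), we may assume that $W\in\cA_n$ and $K_aW\in\cI$. Then $\dv T+c\cdot\Pf\in\fm\cR$. This vanishes on the sphere, and integration gives $c=0$. Put $F=V-W\in\cA_n$. Then $K_aF\equiv J_a$ modulo $\cI$, and
\begin{equation}\label{FT}
F-\dv T\in\cI\cR,\qquad K_aK_bF\in\cI .
\end{equation}
We move $T$ down the chain of Lemma \ref{chain}, preserving (\ref{FT}). Suppose that $T\in N_k\cR$, so that $F\in N_k$. Let $N_k/N_{k+1}$ be simple of type $(U,w)$, and denote images by bars.

If $w<n-1$, then $K_a\bar F$ is primary of level $n-1$, hence zero. So $\bar F$ is primary, hence zero as well. Thus $\dv\bar T=0$. By Proposition \ref{key}(ii), subtracting the divergence of a natural bivector puts $T$ in $N_{k+1}\cR$. This does not change $\dv T$.

If $w=n-1$, then $\bar T$ is primary of de Rham type, so it has a lift $T_0\in\pi N_k$. We replace $(T,F)$ by $(T-T_0,F-\dv T_0)$. By Lemma \ref{lift} and (\ref{divT}), this preserves (\ref{FT}), and it changes $K_aF$ by the divergence of a superpotential.

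If $w=n$, then $\bar T=0$ already.

At the end $T\in\cI\cR$, so $F\in\cI$ and $K_aF\in\cI$. Hence $J$ is congruent modulo $\cI$ to the divergence of a superpotential.

\medskip
\noindent{\it Proof of (b).}
Let $J\in\fm^k$, $k\ge2$, be identically divergence-free. Its image $\bar J\in C^{0,1}$ satisfies $\kappa\bar J=0$. Viewed in $C^{1,0}$ it is $\partial$-closed, so $\bar J_b=D_aX_{ab}$ with $X$ skew. Regard $X$ as an element $X_1\in C^{1,1}$, so that $\bar J=\partial X_1$.

Now $\partial\kappa X_1=\kappa\bar J=0$. By Lemma \ref{exact}, we can successively find $X_r\in C^{r,r}$ with
\[
\kappa X_r=\partial X_{r+1},\qquad r\ge1 .
\]
These vanish for large $r$. We show by descending induction that
\[
X_r=\kappa Y_r+\partial Y_{r+1},\qquad Y_r\in C^{r,r-1}.
\]
Indeed, if this holds for $r+1$, then $\kappa X_r=\partial\kappa Y_{r+1}=\kappa\partial Y_{r+1}$, and $\kappa$ is exact at $C^{r,r}$.

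For $r=1$ we obtain $\bar J=\partial\kappa Y_1$. Since $\pi\bar J=\bar J$, we may replace $Y_1$ by $\pi Y_1$ in this equation. Lift it to a vector $T\in\pi\fm^k$. By Lemma \ref{lift}, $B_{ab}=K_aT_b$ is a superpotential. Moreover $J-\dv B$ is a divergence-free conformal current in $\fm^{k+1}$. After finitely many such steps the current vanishes. The last assertion of (b) follows from (a), applied to the family of all conformal manifolds.

\medskip
\noindent{\it Proof of (c).}
For any superpotential $B$, the vector field $J-\dv B$ has the same divergence as $J$. So (c) follows from (a) and the next Lemma, which is proven in Section \ref{mini}. $\Box$

\begin{lemma}\label{CK}
Let $J$ be a conformal current whose divergence is not identically zero. Then there is a metric on an open subset of $\R^n$ for which $\dv J$ vanishes everywhere but $J$ does not.
\end{lemma}

\section{The dependence on the dimension: The proof of Theorem \ref{dim}.}\label{examples}

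Normalize the Cotton tensor as $C_{bcd}=\frac1{n-3}\nabla_aW_{abcd}$. By (\ref{comm}) and the first Bianchi identity,
\begin{equation}\label{cotton}
K_eC_{bcd}=W_{ebcd}.
\end{equation}

\subsection{Dimensions four and six.}

It suffices to show that there is no non-zero conformal current. Any such current lies in $(\fm^2)_{n-1}$. For $n=4$ this space is zero.

For $n=6$ it is $\cW_2\otimes\cW_3$. We have $\Lambda^1\otimes\cW_2=[3,2]\oplus[2,2,1]\oplus[2,1]$. By Lemma \ref{types}, the vectors in $\cW_2\otimes\cW_3$ therefore form a space of dimension at most two. Write $|W|^2=W_{abcd}W_{abcd}$. Then
\[
K_e\nabla_a|W|^2=-4g_{ae}|W|^2,\qquad K_e(W_{abcd}C_{bcd})=W_{abcd}W_{ebcd}.
\]
The right sides are linearly independent, as one sees from a non-zero Weyl tensor supported on $\R^4\subset\R^6$. So $\nabla_a|W|^2$ and $W_{abcd}C_{bcd}$ span the space of vectors, and no non-zero combination of them is primary. $\Box$

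\subsection{A counterexample in each even dimension $n\ge8$.}

{\it The current.}
Put $k=m-1\ge3$. Let $W^j$ be the $j$-th power of the Weyl tensor as an operator on two-forms, so that $(W^{j+1})_{abcd}=\frac12(W^j)_{abef}W_{efcd}$. Define the symmetric primary tensors
\[
Y_{ae}=(W^k)_{abeb},\qquad X_{ae}=Y_{ae}-\frac{Y_{bb}}{n-2}\,g_{ae},
\]
of level $n-2$, and put
\begin{equation}\label{J}
J_a=(W^{k-1})_{abcd}C_{bcd}-\nabla_bX_{ab}.
\end{equation}
By (\ref{cotton}), $K_e$ maps the first term to $2Y_{ae}$. By (\ref{Kdiv}), it maps $\nabla_bX_{ab}$ to $2X_{ae}-g_{ae}X_{bb}=2Y_{ae}$. So $J$ is a conformal current. By Theorem \ref{obst}, it is the current of a quasi-invariant $V$.

\medskip
\noindent{\it The metric.}
For $a=(a_1,\dots,a_{n-1})$ put $s_r=\sum_ia_i^r$, and assume $s_1=0$. Consider
\[
g=dt^2+\sum_{i=1}^{n-1}e^{2a_it}dx_i^2,\qquad e_0=\partial_t,\quad e_i=e^{-a_it}\partial_{x_i}.
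\]
In the rest of this subsection, sums over $i$ and $j$ are written out. The non-zero covariant derivatives of the frame are $\nabla_{e_i}e_0=a_ie_i$ and $\nabla_{e_i}e_i=-a_ie_0$. The curvature operator is diagonal in this frame, with
\[
R_{0i0i}=-a_i^2,\qquad R_{ijij}=-a_ia_j\ \ (i\ne j),\qquad \mathrm{Ric}=-s_2\,dt^2 .
\]
The frame components of every natural tensor are constant on the manifold and polynomial in $a$. The reflections $x_i\mapsto-x_i$ are isometries, so $J=J_0e_0$. In particular $\dv J=s_1J_0=0$.

We compute $J_0$ modulo $s_2$. The Schouten and Cotton tensors are multiples of $s_2$, so $W_{abcd}\equiv R_{abcd}$ and the first term of (\ref{J}) drops out. We obtain
\[
Y_{ii}\equiv(-a_i^2)^k+\sum_{j\ne i}(-a_ia_j)^k=(-1)^ka_i^ks_k .
\]
Since $X$ is diagonal with constant entries and $s_1=0$,
\[
\nabla_bX_{0b}=\sum_ia_i(X_{00}-X_{ii})=-\sum_ia_iY_{ii}.
\]
Therefore
\[
J_0\equiv(-1)^ks_ks_{k+1}\pmod{s_2}.
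\]
The power sums $s_1,\dots,s_{n-1}$ freely generate the symmetric polynomials, and $3\le k<k+1\le n-1$. So $s_ks_{k+1}$ is not in the ideal $(s_1,s_2)$. Hence $J_0$ is a non-zero polynomial on the hyperplane $s_1=0$.

\medskip
\noindent{\it The closed manifold.}
Take a totally real number field of degree $n-1$. Its real embeddings $\sigma_i$ map its ring of integers onto a lattice $\Gamma\subset\R^{n-1}$. By Dirichlet's unit theorem, the vectors $a=(\log\sigma_i(u^2))_i$, with $u$ a unit, form a lattice of full rank in the hyperplane $s_1=0$. A non-zero polynomial cannot vanish on such a lattice, so we may choose $u$ with $J_0\ne0$.

The map $(t,x_i)\mapsto(t+1,e^{-a_i}x_i)$ is an isometry, and $x_i\mapsto e^{-a_i}x_i$ preserves $\Gamma$. Thus $g$ descends to a closed manifold $M$, a torus bundle over the circle, on which $dt$ is a closed one-form.

Since $\dv J=0$ on $M$, the integral of $V$ is constant on the class $[g]$. On the other hand,
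\[
\int_M\langle J,dt\rangle\,dV_g=J_0\,\mathrm{Vol}(M)\ne0,
\]
whereas $\int_M\langle\dv B,dt\rangle\,dV_g=0$ for every skew two-tensor $B$. By Theorem \ref{obst}(a), $V$ does not decompose on $(M,[g])$. $\Box$

\section{Mini-Appendix: Two postponed claims.}\label{mini}

\subsection{Proof of Lemma \ref{noprim}.}

This claim is also a consequence of the Boe--Collingwood classification of invariant operators; see the discussion in \cite[\S4]{GH}. We give a direct proof. There is nothing to show for $n=4$, so let $n\ge6$.

Since $\cW=\cD\cW_2$, the algebra $Z$ acts on $\cW$ by $\chi_{[2,2],2}$. Consider a primary of type $([\ell,s],w)$ with $3\le w\le n-2$. By (\ref{HC}),
\[
\{|w-m|,\ \ell+m-1,\ s+m-2\}=\{m-2,\ m+1,\ m\}.
\]
As $|w-m|\le m-2$ and $\ell\ge s$, this forces $w=n-2$ and $\ell=s=2$. By Lemma \ref{types}, the only candidate is $\Delta^rW$, where $\Delta=D_aD_a$, $r=m-2\ge1$, and $W$ here denotes the Weyl tensor.

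By (\ref{comm}), on elements of level $v$ we have
\[
[K_b,\Delta]=(n-2-2v)D_b+2D_a\Omega_{ab}.
\]
Summing over $v=2,4,\dots,2r$, the first terms cancel, and
\[
K_b\Delta^rW=2r\,\Delta^{r-1}D_a\Omega_{ab}W .
\]
Evaluate this on a plane wave $h$ with unit covector $p$ and non-zero linearized Weyl tensor. If the result vanished for all $b$, that Weyl tensor would be annihilated by the rotations $p_a\Omega_{ab}$. These generate $\mathfrak{so}(n)$, which annihilates no non-zero Weyl tensor. So $\Delta^rW$ is not primary. $\Box$

\subsection{Proof of Lemma \ref{CK}.}

We adapt the standard argument that a conservation law with non-zero characteristic is non-trivial \cite[\S4.3]{Ol}. In coordinates put $j^a=\sqrt{\det g}\,J^a$ and $f=\partial_aj^a$, where $\partial_a$ now denotes the total derivative. Then $f$ is a non-zero analytic function of the jets of $g$, of some order $s\ge1$.

The principal symbol of its linearization is non-zero at some jet and some covector. After a linear change of coordinates, $f$ therefore depends on $u_s:=\partial_1^su$ for some component $u$ of $g$. Since $f$ is a total divergence, its Euler--Lagrange expression with respect to $u$ vanishes. The coefficient of $\partial_1^{2s}u$ in that expression is $\pm\partial^2f/\partial u_s^2$. Hence
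\[
f=\mu\,u_s+\nu ,
\]
where $\mu\not\equiv0$, and $\mu,\nu$ are independent of $u_s$. So there is a jet with $f=0$ and $\mu\ne0$. Fix the other components of $g$ to be polynomials realizing this jet. Near it, $f=0$ is an analytic equation for $u$ in Cauchy--Kovalevskaya form.

The total derivatives $\partial^\beta f$ can replace the $\partial^\beta u_s$ as jet coordinates, by a triangular change of variables. By the Cauchy--Kovalevskaya theorem, the jets at which they all vanish are the jets of local solutions.

Suppose that $j$ vanishes on all these solutions. Then locally $j^a=\sum_\beta c^a_\beta\,\partial^\beta f$, with finitely many smooth functions $c^a_\beta$ of the jets. Linearize the identity $\partial_aj^a=f$ at a solution. We obtain
\[
\sum_\beta\partial_a\big(c^a_\beta\,\partial^\beta\dot f\big)=\dot f .
\]
Here $\dot f$ can be any analytic germ, by the Cauchy--Kovalevskaya theorem for the linearized equation. So the differential operator on the left is the identity. This is impossible, because its formal adjoint annihilates constants. $\Box$

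\begin{thebibliography}{99}
\bibitem{A6} S. Alexakis, \emph{The decomposition of global conformal invariants VI: The proof of the proposition on local Riemannian invariants}, arXiv:0912.3765.
\bibitem{Abook} S. Alexakis, \emph{The Decomposition of Global Conformal Invariants}, Annals of Mathematics Studies 182, Princeton University Press, 2012.
\bibitem{AH} S. Alexakis, K. Hirachi, \emph{Integral K\"ahler invariants and the Bergman kernel asymptotics for line bundles}, arXiv:1501.02463.
\bibitem{BCO} J. M. Ball, J. C. Currie, P. J. Olver, \emph{Null Lagrangians, weak continuity, and variational problems of arbitrary order}, J. Funct. Anal. 41 (1981), 135--174.
\bibitem{Bo} N. Boulanger, \emph{A Weyl-covariant tensor calculus}, J. Math. Phys. 46 (2005), 053508.
\bibitem{BFL} N. Boulanger, J. Fran\c{c}ois, S. Lazzarini, \emph{A classification of global conformal invariants}, arXiv:1809.05445.
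\bibitem{BGP} T. Branson, P. Gilkey, J. Pohjanpelto, \emph{Invariants of locally conformally flat manifolds}, Trans. Amer. Math. Soc. 347 (1995), 939--953.
\bibitem{CS} A. \v{C}ap, V. Sou\v{c}ek, \emph{Curved Casimir operators and the BGG machinery}, SIGMA 3 (2007), 111.
\bibitem{CKLTY} J. S. Case, A. Khaitan, Y.-J. Lin, A. J. Tyrrell, W. Yuan, \emph{Computing renormalized curvature integrals on Poincar\'e--Einstein manifolds}, arXiv:2404.11319.
\bibitem{CKLTY2} J. S. Case, A. Khaitan, Y.-J. Lin, A. J. Tyrrell, W. Yuan, \emph{Local and global conformal invariants of submanifolds}, arXiv:2604.08372.
\bibitem{CO} W. Casselman, M. S. Osborne, \emph{The $\mathfrak n$-cohomology of representations with an infinitesimal character}, Compositio Math. 31 (1975), 219--227.
\bibitem{DS} S. Deser, A. Schwimmer, \emph{Geometric classification of conformal anomalies in arbitrary dimensions}, Phys. Lett. B 309 (1993), 279--284.
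\bibitem{Ep} D. B. A. Epstein, \emph{Natural tensors on Riemannian manifolds}, J. Differential Geom. 10 (1975), 631--645.
\bibitem{GW} R. Goodman, N. R. Wallach, \emph{Symmetry, Representations, and Invariants}, Springer, 2009.
\bibitem{GH} C. R. Graham, K. Hirachi, \emph{The ambient obstruction tensor and $Q$-curvature}, arXiv:math/0405068.
\bibitem{KV} A. W. Knapp, D. A. Vogan, \emph{Cohomological Induction and Unitary Representations}, Princeton University Press, 1995.
\bibitem{MN} A. Mondino, H. T. Nguyen, \emph{Global conformal invariants of submanifolds}, Ann. Inst. Fourier 68 (2018), 2663--2695.
\bibitem{Ol} P. J. Olver, \emph{Applications of Lie Groups to Differential Equations}, second edition, Springer, 1993.
\bibitem{Wu} V. W\"unsch, \emph{On conformally invariant differential operators}, Math. Nachr. 129 (1986), 269--281.
\end{thebibliography}
\end{document}
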